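\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\EE{\mathcal{E}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\spe{\mathop{\mathrm{sp}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title{Semisimple Quantum Cohomology and Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a smooth projective variety with generically semisimple quantum
cohomology degenerates into two smooth varieties meeting transversally along
$D$. We prove that both have generically semisimple quantum cohomology if and
only if $D$ does. In particular, Bayer's theorem on blow-ups of points extends
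to ordinary double points in every dimension $n\ge3$. For even $n$ we also
prove a converse.
\end{abstract}

\maketitle

\section{Introduction}

Dubrovin conjectured in \cite{Du} that generic semisimplicity of quantum
cohomology is equivalent to the existence of a full exceptional collection.
Bayer \cite{Ba} tested this by showing that semisimplicity survives the
blow-up of points. Iritani's decomposition theorem \cite{Ir} has since settled
the case of an arbitrary smooth centre $Z\subset X$ of codimension at least
two: the blow-up is semisimple if and only if $X$ and $Z$ are. There are
versions for symplectic blow-ups \cite{Cai}, for variations of GIT quotients
\cite{GYY} and for smooth points of orbifolds \cite{Go}, and there are
applications to rationality \cite{KKPY}. These results all concern birational
modifications.

A blow-up is also one half of a degeneration of $X$, the deformation to the
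normal cone. In this note we replace it by an arbitrary degeneration into two
smooth pieces, and assume no birational relation between these pieces and $X$:
\emph{If $X$ has semisimple quantum cohomology and degenerates to
$Y_1\cup_DY_2$, then $Y_1$ and $Y_2$ both have semisimple quantum cohomology
exactly when $D$ does.} This follows from Theorem~\ref{main}, a formula for
the local factors of the quantum cohomology of $Y_1\sqcup Y_2$ that holds for
arbitrary $D$. As a consequence, the points in Bayer's theorem may be
singular: if a nodal variety has a semisimple smoothing, then its blow-up at
the nodes is semisimple (Theorem~\ref{nodes}).

\section{Definitions and notations}\label{Defs}

We work over $\C$. For a projective variety $V$, let
$H_V=H^{\mathrm{ev}}(V,\C)$. Let $\Lambda_V$ be the completed monoid algebra
of the effective classes in $H_2(V,\Z)/\text{torsion}$, with monomials
$Q^\beta$. Let $F_V=\Lambda_V[[\tau]]$, where $\tau$ is the general element of
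$H_V$. This ring is a domain. If $V$ is smooth and connected, the quantum
product on $F_V\otimes H_V$ is defined by the Poincar\'e pairing and the genus
zero Gromov--Witten invariants:
\[
(a\circ b,c)=\cor{a,b,c}
=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle a,b,c,\tau^{\otimes n}\rangle_\beta .
\]

\begin{Def}
Over an algebraic closure of the fraction field of $F_V$, this algebra is a
product of local algebras $A_i$. We put
\[ \sigma(V)=\sum_i z^{\dim A_i}\in\Z[z], \]
and extend $\sigma$ additively to disconnected $V$. We call $V$ semisimple if
$\sigma(V)\in\Z z$.
\end{Def}

A semisimple variety is of Hodge--Tate type, i.\,e.\ $H^{p,q}=0$ for $p\ne q$
\cite{BM,HMT}. The same holds if only the $(p,p)$-quantum cohomology used in
\cite{Ba} is semisimple. Indeed, for $\tau\in\bigoplus H^{p,p}$ the product is
graded by $p-q$. A class $a$ of non-zero degree is then nilpotent, so
$a\circ b=0$ for all $b$ of the opposite degree, and so $a=0$. Thus our notion
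agrees with Bayer's.

The polynomial $\sigma(V)$ can be computed at any \emph{generic parameter}, in
the following sense. It depends only on which polynomials in the structure
constants vanish. Let $g\in F_V$ be the value of one that does not. By the
divisor axiom, $Q^\beta$ occurs in $g$ together with $e^{(\tau,\beta)}$. Hence
$g$ stays non-zero if we rescale the $Q^\beta$ by a character, or push curve
classes forward along a linear map with finite fibres on effective classes. We
may further substitute for $\tau$ a series $\varphi(Q,\tau')$ without constant
term whose differential in $\tau'$ is generically surjective. For if
$g(\varphi)=0$, then by the chain rule all derivatives of $g$ vanish at
$\varphi(Q,0)$, so $g=0$.

Finally, let $\mu$ act by $k$ on $H^{2k}$, and let $\EE=c_1(V)+(1-\mu)\tau$ be
the Euler field. The dimension axiom gives
$\partial_a(\EE\circ)=a\circ{}+[a\circ,\mu]$. Let $\chi$ be a character of the
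quantum algebra, and $\pi$ the projector to its local factor. Differentiating
$\tr(\pi\,\EE\circ)$ and using that $\partial_a\pi$ is off-diagonal, we get
\begin{equation}\label{Euler}
\partial_a\bigl(\chi(\EE)\bigr)=\chi(a).
\end{equation}
The same proof applies on a linear subspace of parameters, for $a$ tangent to
it. For a divisor class $a$, it also applies to the derivation
$Q^\beta\mapsto(a,\beta)Q^\beta$ in place of $\partial_a$.

\section{Semisimple quantum cohomology and degenerations}

\subsection{Motivation and statements}

We say that $X$ \emph{degenerates to} $Y_1\cup_DY_2$ if there is a morphism
$t\colon\XX\to C$ from a smooth projective variety to a smooth curve with the
following properties. The variety $X$ is a smooth connected fibre, and the
fibre over a point $0\in C$ is $Y_1+Y_2$, with smooth divisors $Y_i$ meeting
transversally along $D$. We allow $Y_1$, $Y_2$ and $D$ to be disconnected. By
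resolution of singularities, it is enough to have such a projective family
over a Zariski neighbourhood of $0$.

\begin{Thm}\label{main}
Let $X$ degenerate to $Y_1\cup_DY_2$. If $X$ is semisimple, then
\begin{equation}\label{formula}
\sigma(Y_1)+\sigma(Y_2)=\sigma(X)+2\sigma(D).
\end{equation}
In particular, $Y_1$ and $Y_2$ are both semisimple if and only if $D$ is.
\end{Thm}

Bayer's theorem is the case where $Y_1$ is the blow-up of $X$ at a point,
$Y_2=\P^n$ and $D=\P^{n-1}$. Formula (\ref{formula}) has the shape of the
double point relation of algebraic cobordism \cite{LP}.

\begin{Thm}\label{nodes}
Let $X_0$ be a projective variety of dimension $n\ge3$ whose singular points
are nodes. Suppose that it is a fibre of a flat projective family over a smooth
curve, with smooth general fibre $X$. Let $\tilde X$ be the blow-up of $X_0$ at
a finite set of points containing the nodes.
\begin{enumerate}
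\item If $X$ is semisimple, then so is $\tilde X$.
\item If $n$ is even and the total space of the family is smooth, the converse
holds.
\end{enumerate}
\end{Thm}

The converse fails for $n=3$. The blow-up of the Segre cubic at its ten nodes is
$\overline M_{0,6}$. It arises from $\P^3$ by blowing up points and lines, so it
is semisimple by \cite{Ir}. But a smooth cubic threefold has $H^3\neq0$. This
also shows that (\ref{formula}) needs a hypothesis on $X$.

Like Bayer, we extend a spectral cover over a divisor on which it decomposes.
We do this for an auxiliary variety. The degeneration of $X$ induces a conifold
transition along $D$ between two blow-ups of $\XX\times\P^1$, and our divisor is
the pole $q=1$ of the quantum product of the small resolution. Passing from a
hypersurface to such a blow-up is a familiar device in mirror symmetry
\cite{AAK}. For conifold transitions of threefolds, the invariants were compared
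by Li and Ruan \cite{LR}, and Iritani and Xiao \cite{IX} described the quantum
cohomology of the smoothing as a subquotient of the limit at $q=1$. We extend
these results to a singular locus $D$ of any dimension, and identify the rest of
the limit with two copies of the quantum cohomology of $D$.

\subsection{Further notations}

By the weight spectral sequence \cite{St}, the limit mixed Hodge structure on
$H^*(X)$ is pure if and only if the complexes
\begin{equation}\label{pure}
0\to H^{k-2}(D)\to H^k(Y_1)\oplus H^k(Y_2)\to H^k(D)\to0
\end{equation}
are exact at both ends. Their middle cohomology is then $H^k(X)$.
\emph{We assume this purity from now on.} It is automatic for semisimple $X$,
because the Hodge filtration on each non-zero $H^k(X)$ then has a single jump.

Put $N=\OO(Y_1)|_D$ and $B=\XX\times\P^1$, and let $y$ be the coordinate on
$\P^1$. For $c\in C$, let $V_c$ be the blow-up of $B$ along
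$t^{-1}(c)\times\{0\}$. These varieties form a flat family. We write $G$ for
the class of the exceptional divisor, $e$ for the class of its fibres, and $V$
for $V_c$ with small $c\ne0$. Fix a coordinate on $C$ at $0$, and local
equations $u,v$ of $Y_1,Y_2$ with $t=uv$. The only chart in which $V_c$ can be
singular is
\[ xy=uv-c. \]
So $V_0$ is singular along a copy $\{x=y=u=v=0\}$ of $D$.

Let $\tilde V$ be obtained from $B$ by blowing up first $Y_1\times\{0\}$, and
then the proper transform of $Y_2\times\{0\}$, which is isomorphic to $Y_2$. The
ideal $(y,uv)$ becomes invertible, and the resulting map $\tilde V\to V_0$ is
the small resolution given by blowing up $(u,y)$. Its exceptional locus is a
$\P^1$-bundle $p\colon P\to D$ with fibre coordinate $[u:y]=[x:v]$.

The locus $P$ is the transversal intersection of the divisors lying over
$\{u=y=0\}$ and $\{x=v=0\}$. The divisors over $\{y=v=0\}$ and $\{x=u=0\}$ meet
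it in two disjoint sections $s,s'$. As $x$ and $y$ are functions near $P$, the
normal bundle of $P$ is $\OO(-s)\oplus\OO(-s')$. In particular its top Chern
class vanishes.

Write $H=H_{\tilde V}$, and consider the adjoint maps
\[
r\colon H\to H_D,\quad r(b)=p_*(b|_P),\qquad
\ell\colon H_D\to H,\quad \ell\gamma=(P\hookrightarrow\tilde V)_*\,p^*\gamma .
\]
Let $H_0=\ker r$, and let $W$ be the image of $\ell$. Then $H_0=W^\perp$, and
$W\subset H_0$. The class $\xi$ of the second exceptional divisor of
$\tilde V\to B$ restricts to $s$, so $r(\xi)=1$.

Classes supported on the two exceptional divisors are mapped by $r$ onto the
images of $H^*(Y_1)$ and $H^*(Y_2)$. By (\ref{pure}), $r$ is therefore
surjective, in odd degrees as well. Hence $\ell$ is injective, and the
Mayer--Vietoris sequence identifies $H_0$ with $H_{V_0}$. The specialization map
$\spe\colon H_0\to H_V$ preserves the pairings, and (\ref{pure}) gives
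$\dim H=\dim H_V+2\dim H_D$. So $\spe$ induces an isomorphism
\[ H_0/W\cong H_V. \]

Let $\hat V$ be the blow-up of $V_0$ along $D$, or equivalently of $\tilde V$
along $P$. Its exceptional divisor $S$ is a bundle of quadric surfaces over $D$.
Substituting $c=w^2$ and blowing up $D$, we see that $V$ degenerates to
$\hat V\cup_SK$, where
\[ K=\{xy=uv-w^2\}\subset\P(N\oplus N^{-1}\oplus\OO^3),\qquad S=K\cap\{w=0\}. \]
By deformation to the normal cone of $P$, the variety $\tilde V$ degenerates to
$\hat V\cup_S\tilde K$. Here $\tilde K\supset P$ is the small resolution of
$\{xy=uv\}$ in the same projective bundle. We call $K$ and $\tilde K$ the
\emph{caps}. Both are associated with $N$ through a $\C^*$-action on the fibre.
By adjunction, both have relative anticanonical class $3S$ over $D$.

\subsection{Iritani's results}

We use the following part of \cite[Theorem 1.1, Corollary 1.2 and
Theorem 5.18]{Ir}.

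\begin{Thm}\label{Iritani}
Let $B'$ be the blow-up of a smooth projective variety $B$ along a smooth
connected centre $Z$ of codimension two, and let $e$ be the class of an
exceptional line. Over $\C[Q^{\pm e}][[Q_B,\tau]]$, where $Q_B$ stands for the
Novikov variables of $B$, the quantum algebra of $B'$ is the product of those
of $B$ and $Z$, taken at generic parameters. In particular,
\[ \sigma(B')=\sigma(B)+\sigma(Z). \]
On the first factor, $\EE\circ$ is nilpotent modulo $(Q_B,\tau)$.
\end{Thm}

The last assertion holds because the decomposition preserves Euler fields, and
because the parameter of $B$ has no component in $H^0(B)$ at $Q_B=\tau=0$.

\subsection{The invariants of the transition}

Write the Novikov monomial of a class $\tilde\beta$ on $\tilde V$ as
$q^{(\xi,\tilde\beta)}Q^\beta$, where $\beta$ is its image in $V_0$. We restrict
$\tau$ to $H_0$. The structure constants of $\tilde V$ then lie in
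$\C((q))[[Q,\tau]]$. On the subring
\[ R=\C[q^{\pm1}][[Q,\tau]] \]
we can set $q=1$, which gives a map $R\to F_{V_0}$.

Consider the spaces $M_{n,\hat\beta}$ of genus zero relative stable maps to
$(\hat V,S)$ with $n$ interior markings and a single contact point of order
one. Let $\mathrm{ev}$ be the evaluation at this point, followed by $S\to D$.
With $\beta$ the image of $\hat\beta$ in $V_0$, we define
\[
f=\sum_{\hat\beta,n}\frac{Q^\beta}{n!}\,
\mathrm{ev}_*\Bigl([M_{n,\hat\beta}]^{\mathrm{vir}}\cap
\prod_{i=1}^n\mathrm{ev}_i^*\tau\Bigr),\qquad
\tau_D=\tau|_D-f,\qquad \rho(a)=\partial_a\tau_D
\]
for $a\in H_0$. Since $-S$ is ample over $V_0$, only finitely many effective
classes $\hat\beta$ have a given image and a given degree on $S$. Moreover,
$\beta=0$ does not occur in $f$. Hence $\tau_D\in F_{V_0}\otimes H_D$ has no
constant term. The virtual dimension of $M_{n,\hat\beta}$ is
\begin{equation}\label{vdim}
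\dim D+(c_1(V_0),\beta)-1+n .
\end{equation}

\begin{Prop}\label{transition}
\begin{enumerate}
\item The operators $a\circ$ for $a\in H_0$, and the operator
$\xi\circ{}-(1-q)^{-1}\ell r$, have entries in $R$.
\item At $q=1$ we have $\cor{a,b,c}^{\tilde V}=\cor{\spe a,\spe b,\spe c}^V$ for
$a,b,c\in H_0$, the right side being taken at the parameter $\spe\tau$.
\item There is a constant $\zeta\in\Q^*$ such that at $q=1$
\[ \cor{a,\ell\gamma,b}^{\tilde V}=\bigl(\rho(a)\circ_D\gamma,\,r(b)\bigr)
\qquad(a\in H_0,\ \gamma\in H_D,\ b\in H). \]
Here $\circ_D$ is the quantum product of $D$ at the parameter $\tau_D$, with a
curve class $\beta$ of $D$ weighted by $\zeta^{(N,\beta)}Q^\beta$.
\end{enumerate}
\end{Prop}

The proof rests on a dimension count on the caps. The cohomology of a cap, or
of $S$, is spanned by products $\gamma\alpha$, where $\gamma\in H^*(D)$ and
$\alpha$ is induced by an equivariant algebraic class on the fibre. We call the
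codimension of $\alpha$ the \emph{fibre degree}.

Consider a connected genus zero invariant of a cap relative to $S$. Let it have
$n$ interior markings, $k$ contact points of total order $m$, and a curve class
lying over $\beta\in H_2(D)$. We call it \emph{stable} if $\beta\neq0$ or
$n+k\ge3$. Put $d_0=2m+3$ in the stable case, and $d_0=2m+n+k$ otherwise.

\begin{Lem}\label{cap}
Let the insertions $\gamma_i\alpha_i$ have total fibre degree $d$. If $d<d_0$,
the invariant vanishes. If $d=d_0$, it is a rational multiple of
$\langle\gamma_1,\dots,\gamma_{n+k}\rangle^D_\beta$ in the stable case, and of
$\int_D\prod\gamma_i$ otherwise.

The factor depends only on the $\alpha_i$, the contact orders, and the degrees
of the curve class on $N$ and on the equivariant divisor classes. In the stable
case it is unchanged by adding a marking with $\alpha=1$.
\end{Lem}

\begin{proof}
In the unstable case, the moduli space is a fibre bundle over $D$ whose fibres
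have virtual dimension $d_0$. The claim follows by integrating over the fibres.

In the stable case we use a virtual push-forward argument, as in \cite{Ma2}. By
\cite{ACW}, genus zero relative invariants equal the orbifold invariants of the
root stack along $S$, for roots of sufficiently large and divisible order. Let
$M$ be the corresponding space of twisted stable maps.

Let $\mathfrak P$ be the smooth connected stack of genus zero prestable curves
$\Sigma$ with $n+k$ markings and a line bundle of degree $(N,\beta)$. Let
$\mathfrak P'\to\mathfrak P$ parametrize twisted curves $\Sigma'$ with a
contraction $\Sigma'\to\Sigma$. This map is flat of relative dimension zero
(cf.\ \cite{Be}). Let $\mathfrak S\to\mathfrak P'$ parametrize the sections
over $\Sigma'$ of the associated bundle of root stacks that have the given
discrete data and are stable relative to $\Sigma$. The vertical tangent bundle
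gives this map a perfect obstruction theory, whose rank is $3+(3m-m)=d_0$.

The map $\mathfrak S\to\mathfrak P$ is proper, and
$M=\mathfrak S\times_{\mathfrak P}\overline M_{0,n+k}(D,\beta)$. The tangent
sequence over $D$ and the functoriality of virtual pull-backs \cite{Ma1} show
that $[M]^{\mathrm{vir}}$ arises from
$[\overline M_{0,n+k}(D,\beta)]^{\mathrm{vir}}$ by flat pull-back followed by
virtual pull-back. Pulling back in this way, multiplying by the $\alpha_i$ and
pushing forward defines an operational Chow class on $\mathfrak P$ of
codimension $d-d_0$. Such a class is zero if $d<d_0$, and is a constant if
$d=d_0$.

The constant can be computed for $D=\P^1$ and $\beta=[\P^1]$, with every
$\gamma_i$ the point class. The last assertion then follows from the divisor
axiom.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transition}]
The degeneration formula \cite{Li} writes an invariant of $V$ or $\tilde V$ as a
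sum over bipartite trees. Their vertices carry relative invariants of $\hat V$
and of the cap. Let $j$ be the total fibre degree of the interior insertions at
a cap vertex. Each contact insertion has fibre degree at most two. So by
Lemma~\ref{cap}, the vertex vanishes unless
\begin{equation}\label{bound}
j\ge2(m-k)+
\begin{cases}3&\text{in the stable case,}\\ n+k&\text{otherwise.}\end{cases}
\end{equation}

\emph{Parts (1) and (2).} A class $b\in H$ is represented on $\tilde K$ by the
pull-back of $b|_P$. This has fibre degree at most one, and zero if $b\in H_0$.
Suppose that at most two insertions lie outside $H_0$. Then $j\le\min(2,n)$, so
(\ref{bound}) allows only unstable cap vertices with $k=0$. Such a vertex is
the whole tree, and counts $d$-fold covers of fibres of $p$. The multiple cover
formula \cite{CK} gives $\langle b,b'\rangle=\frac1d(rb,rb')$ for these covers.

The remaining trees consist of a single vertex on $\hat V$ without contact
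points. For a given image in $V_0$, finitely many curve classes occur in this
way. This proves the assertion on $a\circ$. The divisor axiom gives the one on
$\xi\circ$, since the covers contribute $\sum_{d\ge1}q^d(rb,rb')$. For $V$, all
insertions have fibre degree zero on $K$. So exactly the same single vertices
contribute, which proves (2).

The argument for (1) uses only the contraction $\tilde V\to V_0$ and the normal
bundle of $P$. It therefore applies to $\tilde K$ in place of $\tilde V$, for
any $D$ and $N$, and also to the pair $(\tilde K,S)$.

\emph{Part (3), first step.} Let $D$ be a point. Let $w_d$ be the invariant of
$(\tilde K,S)$ of degree $d$ on $\xi$, with one interior insertion
$[P]\in H_0$ and one simple contact at a given point. By what we just showed,
it can be computed on the blow-up of $\tilde K$ along $P$, with no contact
along the new divisor.

This blow-up is a $\P^1$-bundle over $\P^1\times\P^1$. Let $\xi,\xi'$ be the
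classes of the two rulings. The curves in question have degree one on
$\xi+\xi'$, so $d\in\{0,1\}$. The class $[P]$ pulls back to $S\cdot(\xi'-\xi)$,
so exchanging the rulings gives $w_1=-w_0$. Finally, $w_0$ counts the lines
through two points in a fibre $\P^2$ of $\tilde K\to P$. Thus
\begin{equation}\label{w}
\sum_d w_dq^d=1-q.
\end{equation}

\emph{Second step.} To compute $\cor{a,\ell\gamma,b}$, we represent
$\ell\gamma$ by $\gamma[P]$ on $\tilde K$ and by zero on $\hat V$. This
insertion has fibre degree two. By (\ref{bound}), the only cap vertex is the
one containing it. If this vertex is unstable, then $n=k=m=1$. By (\ref{w}),
the sum of these terms vanishes at $q=1$.

If the vertex is stable, then it contains $b$, of which only the part
$r(b)\xi$ matters. Moreover, all $k$ contacts are simple and carry the point
class of the fibre of $S$. Each of the other vertices has one contact point, so
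it contributes a factor $f$.

Let $c_{k,i}$ be the factor of Lemma~\ref{cap} for this stable vertex, with
$i=(N,\beta)$, summed over all degrees on $\xi$. The sum is finite, by the
argument for (1) applied to $(\tilde K,S)$ over $\P^1$. We obtain, at $q=1$,
\begin{equation}\label{raw}
\cor{a,\ell\gamma,b}=\partial_a\sum_{\beta,k,n}c_{k,(N,\beta)}
\frac{Q^\beta}{k!\,n!}
\bigl\langle r(b),\gamma,f^{\otimes k},(\tau|_D)^{\otimes n}\bigr\rangle^D_\beta .
\end{equation}
Taking $D$ to be a point, we find $c_{0,0}=\int\xi\,[P]=1$ by the unit axiom,
and $c_{1,0}=\sum_d d\,w_d=-1$ by the divisor axiom. It remains to show that
$c_{k,i}=(-1)^k\zeta^i$.

\emph{Third step.} Formula (\ref{raw}) also holds for $\tilde K$ in place of
$\tilde V$. It shows that at $q=1$ the operators $a\circ$ with $a\in H_0$
preserve $H_0$, and it describes their action on $H/H_0\cong H_D$. These
operators commute, and we use this in two examples.

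First let $D=\P^1$, with point class $h$, and $N=\OO(i)$. Write
$\tau|_D=t_0+t_1h$ and $f=f_0+f_1h$, and put $g(x)=\sum_kc_{k,i}x^k/k!$. In the
basis $1,h$, the operator $a\circ$ has the matrix
\[
\partial_a\begin{pmatrix}t_0-f_0&Q^{[D]}e^{t_1}g(f_1)\\ t_1-f_1&t_0-f_0\end{pmatrix}.
\]
Commutativity says that $(g+g')(f_1)\,dt_1\wedge df_1=0$. Let $a$ be the point
class of $\tilde K$. Then $\partial_at_1=0$. On the other hand
$\partial_af_1\ne0$, as one line joins a general point of a quadric cone to its
vertex. Hence $dt_1\wedge df_1\ne0$, and so $g'=-g$. This means that
$c_{k,i}=(-1)^kc_{0,i}$.

Therefore (3) holds for every $D$, with the weights $c_{0,(N,\beta)}$ in place
of $\zeta^{(N,\beta)}$. Now let $D=\P^1\times\P^1$ and $N=\OO(i,i')$. On the
classes pulled back from $D$ to $\tilde K$, the map $\tau\mapsto\tau_D$ is
invertible. So the weighted product on $H_D$ is associative, in particular at
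$\tau_D=0$. With $h_1,h_2$ the two rulings and $h=h_1\circ h_2$ the point
class, we have there
\[
h_1\circ h_1=c_{0,i}Q_1,\qquad h_2\circ h=c_{0,i'}Q_2h_1,\qquad
h\circ h=c_{0,i+i'}Q_1Q_2 .
\]
Hence $c_{0,i+i'}=c_{0,i}c_{0,i'}$. As $c_{0,0}=1$, the number $\zeta=c_{0,1}$
is non-zero, and $c_{0,i}=\zeta^i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $L$ be an algebraic closure of the fraction field of $F_{V_0}$, and extend
scalars to $L$. The derivations $\partial_a$ extend uniquely. Write $A_D$ for
the algebra $(H_D,\circ_D)$.

By Proposition~\ref{transition}, the product at $q=1$ makes $H_0$ a commutative
associative algebra. The subspace $W$ is an ideal, and $A_V=H_0/W$ is the
quantum algebra of $V$. For $a\in H_0$ and $b\in H$ we have, at $q=1$,
\begin{equation}\label{module}
a\circ\ell\gamma=\ell\bigl(\rho(a)\circ_D\gamma\bigr),\qquad
r(a\circ b)=\rho(a)\circ_Dr(b).
\end{equation}
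Since $\ell$ is injective, $\rho\colon H_0\to A_D$ is a homomorphism of
algebras. Put $\kappa=\rho(\ell1)$. From
$\ell\gamma\circ\ell1=\ell1\circ\ell\gamma$ we get
\[ \rho(\ell\gamma)=\kappa\circ_D\gamma. \]

\begin{Lem}\label{key}
\begin{enumerate}
\item If $\kappa$ is invertible, then $\sigma(\tilde V)=\sigma(V)+2\sigma(D)$.
\item Let $\chi_D$ be a character of $A_D$ with $\chi_D(\kappa)=0$. Then
$\chi=\chi_D\rho$ is a character of $A_V$, and its local factor has dimension
greater than one.
\end{enumerate}
\end{Lem}

We postpone the proof and deduce the theorem. By Theorem~\ref{Iritani},
\[
\sigma(V)=\sigma(B)+\sigma(X),\qquad
\sigma(\tilde V)=\sigma(B)+\sigma(Y_1)+\sigma(Y_2).
\]
So (\ref{formula}) holds whenever $\kappa$ is invertible.

Let us compute $\rho$ modulo $\tau$ and all $Q^\beta$ with $\beta\notin\Z e$.
The product $\circ_D$ then becomes the cup product. As $(c_1,e)=1$,
formula (\ref{vdim}) shows that only $\beta=e$ contributes to $f$. The
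corresponding relative maps are the proper transforms of the exceptional lines
through $D$, since an additional component in a fibre of $S$ would lower the
degree on $S$. They are parametrized by $D$, which has the expected dimension.
So $f\equiv Q^ef_e$, where $f_e\in H^0(D)$ is positive on every component. For
a divisor class $a$, it follows that
\begin{equation}\label{rhoe}
\rho(a)\equiv a|_D-(a,e)\,Q^ef_e .
\end{equation}

Now embed $F_{V_0}$ into $\C((Q^e))[[Q_B,\tau]]$. By (\ref{rhoe}) with $a=c_1$,
the element $\rho(\EE)$ is invertible modulo $(Q_B,\tau)$. On the factor of
$A_V$ belonging to $B$, the element $\EE$ is nilpotent modulo $(Q_B,\tau)$.
Hence their characteristic polynomials have non-zero resultant.

Suppose that $\kappa$ is not invertible, and take $\chi$ as in
Lemma~\ref{key}(2). Since $\chi(\EE)$ is an eigenvalue of $\rho(\EE)$, the
character $\chi$ must belong to the other factor of $A_V$. This is the quantum
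algebra of $X$ at a generic parameter, which is semisimple. That contradicts
the lemma, and Theorem~\ref{main} follows.

For the lemma we need to know that certain local factors do not split under
deformation. The following is a variant of Hertling's decomposition theorem for
$F$-manifolds \cite{He}.

\begin{Lem}\label{rigid}
Let $k\supset\C$ be an algebraically closed field with derivations
$\partial_i$, which act coefficientwise on $O=k[[y_1,\dots,y_m]]$. Let $M$ be a
finite free commutative $O$-algebra with elements $\EE,a_i,b_j$. Assume that
every character $\chi$ of the geometric generic fibre satisfies
\[ \partial_i\,\chi(\EE)=\chi(a_i),\qquad
\partial_{y_j}\chi(\EE)=\chi(b_j). \]
If the $a_i$ span each local factor of the special fibre, then each of these
factors lifts to a factor of $M$ whose geometric generic fibre is local.
\end{Lem}

\begin{proof}
By Hensel's lemma we may assume that the special fibre is local. Then the $a_i$
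span $M$, so $b_j=\sum_ig_{ij}a_i$ with $g_{ij}\in O$. The derivations
$v_j=\partial_{y_j}-\sum_ig_{ij}\partial_i$ kill every $\chi(\EE)$.

Consider the characteristic polynomial of the trace-free part of multiplication
by $\EE$. Its non-leading coefficients are killed by all $v_j$ and vanish at
$y=0$. Looking at their terms of lowest order in $y$, we see that they are
zero. Hence all characters agree on $\EE$. By differentiation they agree on the
$a_i$, so there is only one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
(1) Embed $R$ into $L[[\eta]]$ by $q=1-\eta^2$, and consider the lattice
\[ M=H_0[[\eta]]+\eta H[[\eta]]. \]
By Proposition~\ref{transition}, it is preserved by the commuting operators
$a\circ$, for $a\in H_0$, and $\theta=\eta\,\xi\circ$. We identify $M/\eta M$
with $H_0\oplus H_D$ by $c+\eta b\mapsto(c,rb)$. By (\ref{module}), the
operators act there as
\[
a\circ(c,\gamma)=\bigl(a\circ c,\ \rho(a)\circ_D\gamma\bigr),\qquad
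\theta(c,\gamma)=\bigl(\ell\gamma,\ \rho(c)\bigr).
\]
As $\kappa$ is invertible, $\rho|_W$ is bijective. So the unit is a cyclic
vector in $M/\eta M$, and hence in $M$.

Let $A$ be the quantum algebra of $\tilde V$ with $\tau$ restricted to $H_0$.
Cyclicity is a rank condition over the fraction field of $R$. So $A$ is
generated by $H_0$ and $\xi$, and is defined over this field. Moreover, $M$ is a
subalgebra of its extension to $L((\eta))$. The formulas above show that
$(c,\gamma)\mapsto(c\bmod W,\ \rho(c)+\gamma\theta)$ is an isomorphism of
algebras
\[
M/\eta M\cong A_V\times A_D[\theta]/(\theta^2-\kappa)
\cong A_V\times A_D\times A_D .
\]
The space $H_0$ maps onto each of the three factors. Since $\rho=d\tau_D$ is
surjective, $\tau_D$ is a generic parameter in the sense of
section~\ref{Defs}. So the local factors of $M/\eta M$ are counted by
$\sigma(V)+2\sigma(D)$.

Now apply Lemma~\ref{rigid} to $M$, with the $a_i$ a basis of $H_0$ and with
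$b_1=-2\eta\xi/q\in M$. The Euler field lies in $H_0$, and the hypothesis on
characters is (\ref{Euler}). It follows that the geometric local factors of $A$
are counted by $\sigma(V)+2\sigma(D)$, and that $H_0$ spans each of them.

Finally, apply Lemma~\ref{rigid} to the unrestricted quantum algebra of
$\tilde V$. This time $k$ is an algebraic closure of the fraction field of
$\C((q))[[Q,\tau]]$, the $y_j$ are coordinates on a complement of $H_0$ in $H$,
and the special fibre is $A$. This proves (1).

(2) The character $\chi$ vanishes on $W$, so it descends to $A_V$. Let
$\chi^\vee\in A_V$ be its dual under the pairing. If its local factor were
spanned by an idempotent $\pi$, we would have
$(\chi^\vee,\chi^\vee)=1/(\pi,\pi)$. So it suffices to show that
$(\chi^\vee,\chi^\vee)=0$.

Let $\nu\in A_D$ be dual to $\chi_D$, so that $\kappa\circ_D\nu=0$. Choose
$\tilde\nu\in H$ with $r(\tilde\nu)=\nu$, and put $a=\ell\nu$ and $b=\ell1$.
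Then $\rho(a)=0$. We expand the associativity relation
\[ (\xi\circ\tilde\nu,\ a\circ b)=(a\circ\xi,\ b\circ\tilde\nu) \]
in $\varepsilon=1-q$.

At $\varepsilon=0$, both $a\circ\xi$ and $b\circ\tilde\nu$ lie in $H_0$ by
(\ref{module}). By Proposition~\ref{transition}(3), each of them pairs with
$c\in H_0$ to give $(\rho(c),\nu)=\chi(c)$. So the right side has the value
$(\chi^\vee,\chi^\vee)$.

On the left, $a\circ b$ vanishes at $\varepsilon=0$, and
$\xi\circ\tilde\nu=\varepsilon^{-1}\ell\nu+O(1)$. By the divisor axiom,
$q\partial_q\cor{\cdot,\cdot,b}=\partial_b\cor{\cdot,\cdot,\xi}$ as bilinear
forms. Hence the left side has the value
\[ -\bigl(\nu,(\partial_b\rho)(a)\bigr). \]
Differentiating the identity $(\nu,\rho(\cdot))|_W=0$ shows that this equals
$(\partial_b\nu,\rho(a))$, which is zero.
\end{proof}

\subsection{Proof of Theorem \ref{nodes}}

By \cite{Ba,Ir}, blowing up a smooth point does not affect semisimplicity in
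either direction. So we blow up only the nodes.

(1) After a double cover of the base, the total space has the local equation
$\sum x_i^2=t^{2k}$ at a node, for some $k\ge1$. It is resolved by $k$
successive blow-ups of points. They attach to $\tilde X$ a chain of $k$ smooth
components of multiplicity one, meeting transversally along smooth quadrics.
Distributing the components alternately, we get a degeneration of $X$ to
$Y_1\cup_DY_2$ in which $\tilde X$ is a component of $Y_1$, and $D$ is a
disjoint union of quadrics. Quadrics are semisimple \cite{CMP}, so
Theorem~\ref{main} applies.

(2) Now $k=1$ at every node. So $Y_1=\tilde X$, and $Y_2$ is a disjoint union
of quadrics of even dimension $n$, with hyperplane sections $D$. The
restriction $H^*(Y_2)\to H^*(D)$ is onto, so (\ref{pure}) is exact at both
ends. Assume that $\tilde X$ is semisimple. It suffices to show that $\kappa$ is
invertible, for then (\ref{formula}) holds and forces $\sigma(X)\in\Z z$.

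We first choose $\XX$ suitably. By (\ref{pure}), $X$ is of Hodge--Tate type, so
the family has finite monodromy. The monodromy around $0$ is unipotent, hence
trivial. After a cover of $C$ that is unramified over $0$, the map
$H^*(\XX)\to H^*(X)$ is therefore onto \cite{De}.

Fix a component $Y$ of $Y_2$, with hyperplane class $h=-[Y]|_Y$. By
(\ref{pure}), some $\delta\in H^n(\XX)$ restricts on $Y$ to the difference of
the two classes of maximal linear subspaces, up to a multiple of $h^{n/2}$.
Subtracting a multiple of $[Y]^{n/2}$ removes this term. From now on we consider
only the factor of $A_D$ belonging to $D\cap Y$.

The determinant of $\kappa$ is non-zero if it is so after a specialization. Set
$Q^\beta=0$ whenever $\beta$ has positive degree over $C$. On $V$, the divisors
$G$ and $Y_1\times\P^1$ lie over different points of $C$. So their quantum
product is now zero, and $G\circ[Y_1]=\ell\gamma$ in $H_0$ for some $\gamma$.
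Thus
\[ \rho(G)\circ_D\rho([Y_1])=\kappa\circ_D\gamma. \]
By (\ref{rhoe}), $\rho(G)$ is invertible. It remains to show the same for
$\rho([Y_1])$.

The part of $V_0$ over $Y$ is the product of $Y$ with a pair of lines, and $Y$
can be contracted in $\XX$. So the class $\lambda$ of a line in $Y$ spans an
extremal ray, and we may set $Q^\beta=0$ for $\beta\notin\Z\lambda$. We also set
$\tau=s\delta$, with a formal variable $s$. Then $\tau|_D=0$ and
$(c_1,\lambda)=n-1$. By (\ref{vdim}), the coefficient of $Q^{d\lambda}s^j$ in
$f$ has codimension
\[ 1-d(n-1)+j(n/2-1). \]
For $d\ge1$ and $j\le2$, this is negative unless $(d,j)=(1,2)$. So
$f=cQ^\lambda s^2+O(s^3)$ with a constant $c$.

We claim that $c\ne0$. The relative maps in question lie over lines in the copy
$\{x=y=0\}$ of $Y$. A line contained in $D$ has only one effective lift of
degree one on $S$, given by the positive summand of
$N\oplus N^{-1}\oplus\OO^2$. So the moduli space has the same points as the
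space of relative maps of degree one to $(Y,D\cap Y)$. It has the expected
dimension, and the lines transversal to $D$ are dense in it.

Hence $c$ is a positive multiple of an intersection number on the quadric of
dimension $n-2$ that parametrizes the lines in $Y$ through a general point of
$D$. On this quadric, $\delta$ induces the difference of the two classes of
maximal linear subspaces. Its square is $\pm2$, which proves the claim.

Since $([Y_1],\lambda)=1$, the divisor axiom gives
\[ \rho([Y_1])=h-cQ^\lambda s^2+O(s^3). \]
Modulo $s^3$, the parameter $\tau_D$ is a multiple of the unit, so $\circ_D$ is
the small quantum product of an odd-dimensional quadric. For this product, $0$
is a simple eigenvalue of $h$, because the characteristic polynomial is
$x^n-4\zeta Q^\lambda x$. Therefore the determinant of $\rho([Y_1])$ has order
exactly two in $s$. This proves the theorem. \qed

\subsection{Further questions}

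Our method does not cover degenerations with triple points. Let $X$ be
semisimple, and consider an arbitrary semistable degeneration with components
$Y_i$ and intersections $Y_I=\bigcap_{i\in I}Y_i$. It is natural to ask whether
\[ \sigma(X)=\sum_{I\ne\emptyset}(-1)^{|I|-1}\,|I|\,\sigma(Y_I). \]
The variety $V_0$ then has singularities $xy=u_1\cdots u_k$, for which we have
no analogue of Proposition~\ref{transition}.

We proved (\ref{formula}) for any $X$, provided that the limit Hodge structure
is pure and $\kappa$ is invertible. A criterion for the second condition
directly in terms of the pairs $(Y_i,D)$ would be useful. One would also like
to lift the decomposition in Lemma~\ref{key} to quantum $D$-modules.

\section{Relation to Dubrovin's conjecture}

Combined with Dubrovin's conjecture, Theorem~\ref{main} predicts the following.
If $X$ degenerates to $Y_1\cup_DY_2$, and if $X$ and $D$ have full exceptional
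collections, then so do $Y_1$ and $Y_2$. For the deformation to the normal cone
of a centre with a full exceptional collection, this is Orlov's theorem
\cite{Or}.

For a node of even dimension $n$, the quadrics $Y$ and $D$ have cohomology of
rank $n+2$ and $n$. So by (\ref{formula}), blowing up the node adds $n-2$
idempotents to the quantum cohomology of a semisimple smoothing. This agrees
with Kuznetsov's simultaneous categorical resolution \cite{Ku}, in which the
complement of $n-2$ exceptional objects in $D^b(\tilde X)$ deforms to $D^b(X)$.

\end{document}
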